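\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\phi}{\varphi}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}

\title{Resonant Relaxation of Newtonian Particles\\ at Thermal Equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study $N$ particles which obey Newton's equations with a smooth mean-field interaction, without noise, in a stable thermal equilibrium. We prove that, on the time scale $\sqrt N$, the first integrals of the one-particle motion and their fluctuations follow closed nonlinear equations with an explicit dressed interaction. Neither Landau damping nor a non-resonance condition is assumed. For a plasma in a fixed magnetic field, the fluctuations converge to the unique solution of the two-dimensional gyrokinetic equation with Gaussian initial data. For a softened spherical star cluster, every limit point solves the equations of vector resonant relaxation, with a collective correction.
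\end{abstract}

\section{Introduction}

In~\cite{TM} and~\cite{OD}, Taylor and McNamara, then Okuda and Dawson, found that a magnetized plasma at thermal equilibrium crosses the field lines much faster than collisions allow. In~\cite{RT}, Rauch and Tremaine predicted a similar effect for the orbital planes of stars in a spherical cluster, now called vector resonant relaxation. In both cases a part of the fluctuating force, whose size is $N^{-1/2}$, survives the average over an orbit. It should therefore act in a time of order $\sqrt N$, long before the collisional time $N$.\medskip

The rigorous theory of Newtonian particles stops well before this time. The fluctuations follow the linearized Vlasov equation on bounded time intervals~\cite{BH,DJ2}, and the first correction is known near equilibrium up to a small power of $N$~\cite{DSR}. The scale $\sqrt N$ has been reached for first-order systems with no fast motion, as in Flandoli's theorem on point vortices with random intensities~\cite{Fl}. The closest work is that of Duerinckx and Jabin~\cite{DJ}. They conjecture that degenerate conservative systems at thermal equilibrium have a well-posed conservative dynamics on the scale $\sqrt N$. They prove it for uniformly distributed smooth vortices on the torus, where the inverse temperature and the linearized dynamics both vanish, and they leave this time scale open in general.\medskip

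In this paper, we reach the scale $\sqrt N$ for Newton's equations. The particles then complete a number of revolutions of order $\sqrt N$, and the system may carry undamped waves as large as the fluctuations under study.\medskip

\textbf{The model.} Let $\mathbb D$ be $\T^d=(\R/2\pi\Z)^d$ or $\R^d$, let $B$ be a real antisymmetric matrix and let $U$ be a smooth function on $\mathbb D$. If $\mathbb D=\R^d$, we suppose that $U(x)\geq c|x|^{\alpha}-C$ for some $c,C,\alpha>0$. The interaction is
\[W(x)=\sigma\int\cos(k\cdot x)\,\kappa(dk),\qquad\sigma\in\{+1,-1\},\]
where $\kappa$ is a finite positive symmetric measure on $\Z^d$ (respectively $\R^d$) with moments of all orders. The points $z_i=(x_i,v_i)\in\mathbb D\times\R^d$ solve
\begin{equation}
\dot x_i=v_i,\qquad\dot v_i=Bv_i-\nabla U(x_i)-\frac1N\sum_{j=1}^N\nabla W(x_i-x_j).\tag{$\Sigma_N$}
\end{equation}
We fix $\beta>0$. The flow preserves the Gibbs probability measure $\P_N$, whose density is proportional to $e^{-\beta H_N}$, with
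\[H_N=\sum_{i}\Big(\frac{|v_i|^2}2+U(x_i)\Big)+\frac1{2N}\sum_{i,j}W(x_i-x_j).\]
Let $\mu$ be a mean-field equilibrium, i.e., a probability measure such that
\[\mu(dz)\propto e^{-\beta h(z)}dz,\qquad h(x,v)=\frac{|v|^2}2+\Phi(x),\qquad\Phi=U+W*\mu.\]
We always assume that it is stable: there exists $\theta\in(0,1)$ such that, for any probability measure $\nu$,
\begin{equation}
-\frac\beta2\iint W(x-x')\,d(\nu-\mu)\,d(\nu-\mu)\leq\theta\,\Ent(\nu|\mu).\tag{S}\label{S}
\end{equation}
This is automatic if $\sigma=1$. If $\sigma=-1$, it holds whenever $\mu$ is the unique minimizer of the free energy and is non-degenerate (lemma~\ref{stab}).\medskip

The one-particle motion is generated by $Af=\{f,h\}$, where
\[\{f,g\}=\nabla_xf\cdot\nabla_vg-\nabla_vf\cdot\nabla_xg+\nabla_vf\cdot B\nabla_vg.\]
We denote by $\Pi$ the time average along this motion, which is the orthogonal projection of $L^2(\mu)$ onto $\ker A$. We set
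\[z_i^N(\tau)=z_i(\sqrt N\tau),\qquad\xi^N_\tau(f)=\frac1{\sqrt N}\sum_{i=1}^N\Big(f\big(z_i^N(\tau)\big)-\mu(f)\Big).\]
Let $W_x(x',v')=W(x-x')$. The \emph{dressed potential} of a field $\xi$ is the unique bounded solution $\psi$ of the linear equation
\begin{equation}
\psi(x)=\xi(\Pi W_x)-\beta\,\mu\big(W_x\,(\psi-\Pi\psi)\big),\label{dress}
\end{equation}
see section~\ref{secdress}. It depends only on the restriction of $\xi$ to $\ker A$. We denote by $\psi^N_\tau$ the dressed potential of $\xi^N_\tau$.

\begin{theo}\label{main}
Let $g$ be a smooth bounded function with bounded gradient such that $\{g,h\}=0$. For any $T>0$, the random variables
\[\sup_{0\leq\tau\leq T}\Big|\,\xi^N_\tau(g)-\xi^N_0(g)-\int_0^\tau\xi^N_s\big(\Pi\{g,\psi^N_s\}\big)\,ds\,\Big|\]
and
\[\sup_{0\leq\tau\leq T}\Big|\,g\big(z^N_1(\tau)\big)-g\big(z^N_1(0)\big)-\int_0^\tau\Pi\{g,\psi^N_s\}\big(z^N_1(s)\big)\,ds\,\Big|\]
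converge to $0$ in $L^1(\P_N)$. They converge to $0$ in probability if the initial distribution is $\mu^{\otimes N}$.
\end{theo}

Since $\Pi\{g,\psi\}=\{g,\Pi\psi\}$, motion on this time scale comes from first integrals whose Poisson brackets do not vanish. Both examples mentioned above have such integrals.\medskip

\textbf{The magnetized plasma.} Let $\mathbb D=\T^d$ with $d\in\{2,3\}$, $U=0$ and $W(x)=\sum_kw_ke^{ik\cdot x}$ with $w_k\geq0$. Let $Bv=b(v_2,-v_1)$ if $d=2$ and $Bv=b(v_2,-v_1,0)$ if $d=3$, where $b\neq0$ is fixed. Then $\mu$ is the homogeneous Maxwellian. The Larmor vector and the guiding centre of a particle are
\[\rho=b^{-1}(-v_2,v_1)\in\R^2,\qquad q=(x_1,x_2)-\rho\in\T^2.\]
Let $V$ be the Hilbert space of the functions $g(q,\rho)$ which are radial in $\rho$ and for which $\|g\|_V=\|(1+|\rho|^2)^{-1}g\|_{H^4(\T^2\times\R^2)}$ is finite. If $d=3$, we identify $\Z^2$ with $\Z^2\times\{0\}$. For $k\in\Z^2$ we define, with $J_0$ the Bessel function,
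\[j_k(q,\rho)=J_0(|k||\rho|)\,e^{ik\cdot q},\qquad\Gamma_k=\mu(|j_k|^2),\qquad\varepsilon_k=1+\beta w_k(1-\Gamma_k).\]
With $\nabla^\perp=(-\partial_2,\partial_1)$, the gyrokinetic equation is
\begin{equation}
\partial_\tau\zeta+\operatorname{div}_q\big(u[\zeta]\,\zeta\big)=0,\qquad u[\zeta]=\frac1b\sum_{k\in\Z^2}\frac{w_k}{\varepsilon_k}\,\zeta(j_{-k})\,\nabla_q^\perp j_k.\tag{G}\label{G}
\end{equation}
It is understood against the smooth compactly supported elements of $V$.

\begin{theo}\label{plasma}
Let $\beta,T>0$ and $m\geq1$. Equation~\eqref{G} has at most one solution in $C([0,T],V')$ with a given initial value. Let $\zeta^N$ be the restriction of $\xi^N$ to $V$. Under $\P_N$, and also under $\mu^{\otimes N}$,
\[\big(\zeta^N,(q_i^N,|\rho_i^N|)_{i\leq m}\big)\longrightarrow\big(\zeta,(q_i,r_i)_{i\leq m}\big)\]
in distribution on $C([0,T],V'\times(\T^2\times\R_+)^m)$, where $\zeta$ solves~\eqref{G} and
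\[\dot r_i=0,\qquad\dot q_i=u[\zeta_\tau](q_i,r_i).\]
At time $0$, the field and the $m$ pairs $(q_i,r_i)$ are independent, each pair has the law of $(q,|\rho|)$ under $\mu$, and $\zeta_0$ is a centred Gaussian field. Under $\mu^{\otimes N}$, the variance of $\zeta_0(g)$ is $\Var_\mu(g)$. Under $\P_N$, the limit is stationary and this variance is
\[\Var_\mu(g)-\sum_{k\in\Z^2\setminus\{0\}}\frac{\beta w_k}{1+\beta w_k}\,|\mu(gj_k)|^2.\]
\end{theo}

In the stationary case, a guiding centre with Larmor radius $r$ has mean square velocity
\[\frac1{b^2}\sum_{k\in\Z^2}|k|^2J_0(|k|r)^2\,\frac{w_k^2\,\Gamma_k}{\varepsilon_k(1+\beta w_k)}.\]
This is the spectrum of thermal convective cells obtained formally in~\cite{OD,KLO}. Equations of the type~\eqref{G} come from~\cite{DKOL}. Gyrokinetic models are usually justified from the Vlasov equation in a strong field (see for instance~\cite{FS}), whereas $b$ is fixed here.\medskip

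\textbf{The star cluster.} Let $\mathbb D=\R^3$, $B=0$ and $W(x)=-(\delta^2+|x|^2)^{-1/2}$ with $\delta>0$. We suppose that $U$ is radial, real-analytic and subharmonic, that~\eqref{S} holds, and that $\Phi$ is not of the form $c_0+c_1|x|^2$. An example is $U=(1+|x|^2)^{\alpha/2}$ with any $\alpha>0$ and any $\beta<\delta$. We write $I=(E,L)=(h,x\times v)$. We shall see that $\Pi f$ is always a function of $I$, and that the averaged torque of a potential $\psi$ is
\[\Tc[\psi]=-\Pi(x\times\nabla\psi)=\nabla_L(\Pi\psi)\times L.\]
We fix a sequence $(\gamma_n)$ in $C_c^\infty(\R^4)$ which is dense in $C^1_0(\R^4)$, and we identify $\gamma_n$ with $\gamma_n\circ I$.

\begin{theo}\label{stars}
Under $\P_N$, the sequence $\big((\xi^N(\gamma_n))_{n},I(z_1^N)\big)_{N\geq1}$ is tight in $C([0,T],\R^{\mathbb N}\times\R^4)$. Any limit point $(\xi,E,L)$ is stationary and satisfies
\[\frac d{d\tau}\xi_\tau(\gamma_n)=\xi_\tau\big(\Tc[\psi_\tau]\cdot\nabla_L\gamma_n\big),\qquad\dot E=0,\qquad\dot L=\Tc[\psi_\tau](E,L)\]
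in integral form, where $\psi_\tau$ is the dressed potential of $\xi_\tau$. In particular $|L|$ is constant. Moreover, when $\tau\to0$, the ratio $(L(\tau)-L(0))/\tau$ converges in $L^2$ to a vector which is almost surely nonzero.
\end{theo}

Thus the orbital planes turn on the scale $\sqrt N$ while the shapes of the orbits stay frozen. The usual model~\cite{KT,FBC} is designed for stars around a dominant central mass and omits the last term of~\eqref{dress}. When the gravity of the cluster is comparable to the external force, this term is present at leading order.\medskip

We do not treat singular interactions or the limit $\tau\to\infty$. In theorem~\ref{stars}, we do not prove that the limit point is unique: the torque is not Lipschitz at $L=0$, so the argument used for the plasma does not apply.\medskip

Section~\ref{equil} gathers the facts we need on the Gibbs measure. Section~\ref{strategy} describes the method, and sections~\ref{proof1}, \ref{proof2} and~\ref{proof3} prove the three theorems. A classical property of central forces is recalled in the appendix.

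\section{Results on the equilibrium state}\label{equil}

\subsection{Factorization of the interaction}

Let $\Hc$ be the real Hilbert space $L^2(\kappa)$, whose scalar product is denoted by a dot. We define $\phi_0(x)\in\Hc$ by $\phi_0(x)(k)=\cos(k\cdot x)+\sin(k\cdot x)$, and we set $\phi=\phi_0-\mu(\phi_0)$. The map $\phi$ and all its derivatives are bounded. Since $\kappa$ is symmetric, $W(x-x')=\sigma\,\phi_0(x)\cdot\phi_0(x')$. We omit the time index of $\xi^N$ when it plays no role. Expanding the square in $H_N$, we get
\[\P_N=D_N\,\mu^{\otimes N},\qquad D_N=\frac1{Z_N}\exp\Big(-\frac{\sigma\beta}2\,|\xi^N(\phi)|^2\Big).\]
The covariance $\Lambda=\mu(\phi\otimes\phi)$ is a trace class operator on $\Hc$. We fix an orthonormal basis of eigenvectors of $\Lambda$, with eigenvalues $\lambda_j$, and we denote by $\phi_j$, $j\geq1$, the coordinates of $\phi$.

\subsection{The stability condition}

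Let $\mu_U$ be the probability measure proportional to $e^{-\beta(|v|^2/2+U)}dz$. The free energy $\Fc(\nu)=\Ent(\nu|\mu_U)+\frac\beta2\iint W\,d\nu\,d\nu$ satisfies
\[\Fc(\nu)-\Fc(\mu)=\Ent(\nu|\mu)+\frac{\sigma\beta}2|\nu(\phi)|^2.\]
Hence~\eqref{S} implies that $\mu$ is the unique minimizer of $\Fc$.

\begin{lem}\label{stab}
Let $\sigma=-1$. Condition~\eqref{S} holds if $\beta|W(0)|<1$. It also holds if $\mu$ is the unique minimizer of $\Fc$ and $\beta\|\Lambda\|<1$.
\end{lem}

\begin{proof}
Pinsker's inequality gives $|\nu(\phi)|^2\leq2|W(0)|\Ent(\nu|\mu)$, whence the first claim. For the second one, suppose that $y_n=\nu_n(\phi)$ satisfies $\frac\beta2|y_n|^2>(1-\frac1n)\Ent(\nu_n|\mu)$ for all $n\geq2$. The entropies are bounded, so $(\nu_n)$ is tight, and any limit point minimizes $\Fc$. Therefore $y_n\to0$. Let $\|\Lambda\|<c<1/\beta$. For large $n$,
\[\Ent(\nu_n|\mu)\geq\frac{|y_n|^2}c-\ln\mu\big(e^{y_n\cdot\phi/c}\big)\geq\frac{|y_n|^2}{2c},\]
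which is a contradiction.
\end{proof}

If $\sigma=-1$, condition~\eqref{S} and the variational formula for the entropy give
\begin{equation}
\forall y\in\Hc\qquad\ln\mu(e^{y\cdot\phi})\leq\frac{\theta|y|^2}{2\beta},\label{subg}
\end{equation}
and so $\beta\Lambda\leq\theta$. Let $L^2_0$ be the space of the centred functions of $L^2(\mu)$, with scalar product $\la\cdot,\cdot\ra$. We define on it
\[\Kc f=\phi\cdot\mu(\phi f),\qquad M=1+\sigma\beta\Kc,\qquad\la f,f'\ra_*=\la f,M^{-1}f'\ra.\]
For both signs, $M$ is bounded and self-adjoint, and $M\geq1-\theta$. We write $L^2_*$ for $L^2_0$ endowed with the equivalent scalar product $\la\cdot,\cdot\ra_*$.

\subsection{Static fluctuations}

The next result belongs to the classical theory of mean-field Gibbs measures (see~\cite{BB}). We prove it in the form that we use. The letter $\xi$, without index, denotes the centred Gaussian field on $L^2_0$ with covariance $\la\cdot,\cdot\ra_*$, extended by $\xi(1)=0$.

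\begin{prop}\label{static}
Let $f$ and $f'$ be measurable functions with values in a separable Hilbert space.

\textbf{(a)} There exists $r>1$ such that, for all $\ell\geq2$ and $N\geq1$,
\[\|\xi^N(f)\|_{L^\ell(\P_N)}+\|f(z_1)\|_{L^\ell(\P_N)}\leq C_\ell\,\|f\|_{L^{r\ell}(\mu)}.\]

\textbf{(b)} If $f$ is bounded then, under $\P_N$, $(f'(z_1,\dots,z_m),\xi^N(f))$ converges in distribution to $(f'(z),\xi(f))$, where $z$ has law $\mu^{\otimes m}$ and is independent of $\xi$.

\textbf{(c)} Tightness and convergence to $0$ in probability under $\P_N$ imply the same properties under $\mu^{\otimes N}$.
\end{prop}

\begin{proof}
Here $\E$ is the expectation under $\mu^{\otimes N}$. We first show that, for some $p>1$,
\begin{equation}
\sup_N\E\exp\big(-p\sigma\beta|\xi^N(\phi)|^2/2\big)<\infty.\label{Lp}
\end{equation}
We may assume that $\sigma=-1$. Let $P$ be the projection onto the first $n$ coordinates of $\Hc$. Writing $e^{t|y|^2/2}$ as a Gaussian Laplace transform and using~\eqref{subg}, we get
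\[\E\exp\big(t|\xi^N(P\phi)|^2/2\big)\leq(1-t\theta/\beta)^{-n/2}\qquad\text{for }0<t<\beta/\theta.\]
Let $\phi'=\phi-P\phi$. By H\"older's inequality, it remains to find, for any given $t>0$, an integer $n$ such that $\E\exp(t|\xi^N(\phi')|^2)$ is bounded in $N$. By symmetrization, this quantity is at most
\[\E\exp\Big(\frac{4t}N\Big|\sum_i\epsilon_i\phi'(z_i)\Big|^2\Big),\]
where the $\epsilon_i$ are independent uniform signs. Let $S=N^{-1}\sum_i|\phi'(z_i)|^2$. If $16tS\leq1$, the same Gaussian transform bounds the expectation over the signs by $(1-8tS)^{-1/2}\leq\sqrt2$. Otherwise, we bound the exponential by $\exp(4tN\|\phi\|_\infty^2)$. Let $t'=16t(4t\|\phi\|^2_\infty+1)$. By dominated convergence, we can choose $n$ so that $\mu(e^{t'|\phi'|^2})\leq e$. Markov's inequality then bounds the probability of $\{16tS>1\}$ by $\exp(-4tN\|\phi\|_\infty^2)$. This proves~\eqref{Lp}.

By the central limit theorem in Hilbert spaces, under $\mu^{\otimes N}$ the pair $(\xi^N(f),\xi^N(\phi))$ converges to $(\eta(f),\eta(\phi))$, where $\eta$ is the white noise on $L^2_0$. It is asymptotically independent of $(z_1,\dots,z_m)$, which contribute $O(N^{-1/2})$. By~\eqref{Lp}, $Z_N$ has a finite positive limit and $D_N$ is bounded in $L^p$. Tilting $\eta$ by $\exp(-\sigma\beta|\eta(\phi)|^2/2)$ gives the covariance $M^{-1}$, whence (b). Point (a) follows from the H\"older and Marcinkiewicz--Zygmund inequalities, with $r=p/(p-1)$. Finally $\mu^{\otimes N}(\cdot)\leq\mu^{\otimes N}(D_N<s)+\P_N(\cdot)/s$ for any $s>0$, and $D_N$ converges in distribution to a positive variable. This gives (c).
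\end{proof}

\subsection{The dressed potential}\label{secdress}

The operator $\Pi$ is the conditional expectation given the invariant sets, so it acts on $\Hc$-valued functions and preserves boundedness. We write $f^\perp=f-\Pi f$ and we define
\[\Ec=1+\sigma\beta\,\mu(\phi^\perp\otimes\phi^\perp),\qquad a=\Ec^{-1}\Pi\phi.\]
Since $\mu(\phi^\perp\otimes\phi^\perp)\leq\Lambda$, we have $\Ec\geq1-\theta$, and $a$ is a bounded $\Hc$-valued function. A bounded solution of~\eqref{dress} has the form $\phi_0\cdot Y$ with $Y=\sigma\xi(\Pi\phi)-\sigma\beta\mu(\phi\,\psi^\perp)$, that is, $\Ec Y=\sigma\xi(\Pi\phi)$. The unique solution is therefore $\psi=\sigma\,\phi_0\cdot\xi(a)$, and
\begin{equation}
\Pi\{g,\psi\}(z)=\sigma\,\xi(a)\cdot\Pi\{g,\phi\}(z),\qquad\xi\big(\Pi\{g,\psi\}\big)=\sigma\,\xi(a)\cdot\xi\big(\Pi\{g,\phi\}\big).\label{bilin}
\end{equation}
For $\xi^N$ these are identities, and the choice of a version of $\Pi$ is irrelevant because $\P_N$ is invariant and has a density. For a Gaussian field, as in theorem~\ref{stars}, they define the left-hand sides.

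\section{Strategy of proof}\label{strategy}

\subsection{Evolution of the fluctuation field}

Let $\Cc=\{f-\mu(f):f\in C_c^\infty\}$. The function $h$ is proper, so its flow is complete and preserves $\Cc$. Thus $\Cc$ is a core for the skew-adjoint operator $A$ on $L^2_0$. We set $G=MA$. Since $\la Gf,f'\ra_*=\la Af,f'\ra$, the operator $G$ is skew-adjoint on $L^2_*$, with the same domain and the same core. Both operators have the kernel $\Nc=\Pi L^2_0$.

\begin{prop}\label{gen}
Let $f\in\Cc$, or let $f=g$ be as in theorem~\ref{main}. Then
\begin{align*}
\frac d{d\tau}f(z_i^N)&=\sqrt N\,Af(z_i^N)+\sigma\,\xi^N(\phi)\cdot\{f,\phi\}(z_i^N),\\
\frac d{d\tau}\xi^N(f)&=\sqrt N\,\xi^N(Gf)+\sigma\,\xi^N(\phi)\cdot\xi^N(\{f,\phi\}).
\end{align*}
The functions $Af$, $Gf$ and $\{f,\phi\}$ are bounded.
\end{prop}

\begin{proof}
The particles move in the potential $\Phi+\sigma N^{-1/2}\phi_0\cdot\xi^N(\phi)$, which gives the first formula. We sum it over $i$. We have $\mu(Af)=0$ and, integrating by parts,
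\[\mu(\{f,\phi\})=-\beta\mu(fA\phi)=\beta\mu(\phi Af).\]
Hence $\sigma\xi^N(\phi)\cdot\mu(\{f,\phi\})=\xi^N(\sigma\beta\Kc Af)$, and the second formula follows.
\end{proof}

\subsection{Sketch of proof of theorem~\ref{main}}

We fix $g$ and we write $Xf=\{g,f\}$. To a tensor $S=\sum_lf_l\otimes f'_l$, we associate
\[S(\xi,\xi)=\sum_l\xi(f_l)\,\xi(f_l'),\qquad S(z,\xi)=\sum_lf_l(z)\,\xi(f'_l).\]
By proposition~\ref{gen} and formula~\eqref{bilin}, the two expressions in theorem~\ref{main} are the time integrals of $\Theta(\xi^N,\xi^N)$ and $\Theta(z_1^N,\xi^N)$, where
\begin{equation}
\Theta=\sigma\sum_j\big(X\phi_j\otimes\phi_j-\Pi X\phi_j\otimes a_j\big).\label{Theta}
\end{equation}
The series converges absolutely in $L^2_0\otimes L^2_0$. The fast dynamics acts on the two kinds of observables through
\[G_1=A\otimes1+1\otimes G\ \text{ on }L^2_0\otimes L^2_*,\qquad G_2=G\otimes1+1\otimes G\ \text{ on }L^2_*\otimes L^2_*.\]

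\textbf{Step 1:} We check that the dressing removes the contribution of the frequency zero to these observables.\smallskip

\textbf{Step 2:} We prove that two modes with opposite nonzero frequencies do not contribute either. The reason is that $g$ generates a symmetry of the one-particle motion.\smallskip

\textbf{Step 3:} We deduce that $\Theta$ is nearly in the range of $G_1$, and that its symmetric part $\Theta^s$ is nearly in the range of $G_2$.\smallskip

\textbf{Step 4:} We add correctors of size $N^{-1/2}$ to $\xi^N(g)$ and $g(z_1^N)$, and we bound the errors by stationarity.\medskip

The last step is the method of perturbed test functions of Papanicolaou, Stroock and Varadhan~\cite{PSV}. D.~A.~Dawson~\cite{Da} and Gorny~\cite{Go} use it on the same time scale for mean-field diffusions, whose fast variables are damped. The cancellation in step~2 replaces this damping. It is analogous to the decoupling of fast waves from slow modes in geophysical fluids~\cite{EM}.

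\section{Proof of theorem~\ref{main}}\label{proof1}

The vector field $X$ is smooth, bounded and divergence free, and $Xh=0$. Its flow is thus complete and preserves $\mu$. By Jacobi's identity, it commutes with the flow of $h$. Consequently the unitary group $e^{sX}$ commutes with $e^{tA}$ and with $\Pi$, and it preserves each eigenspace of $A$. The domain of its generator contains the smooth bounded functions with bounded gradient, and it is stable under $\Pi$. In particular the matrix
\[c_{lj}=\mu(\phi_l^\perp X\phi_j)=\mu(\phi_l^\perp X\phi_j^\perp)=\mu(\phi_lX\phi_j^\perp)\]
is antisymmetric.

\subsection{The zero frequency}

Let $\Pi_*$ be the orthogonal projection of $L^2_*$ onto $\Nc$.

\begin{lem}\label{zero}
We have $(\Pi\otimes\Pi_*)\Theta=0$, $(\Pi_*\otimes\Pi_*)\Theta^s=0$ and $\E\,\Theta(\xi,\xi)=0$.
\end{lem}

\begin{proof}
For $f\in L^2_0$, the function $Mf^\perp=f^\perp+\sigma\beta\,\phi\cdot\mu(\phi^\perp f)$ is orthogonal to $\Nc$ in $L^2_*$. Applying this to the coordinates of $\phi$, we see that $M\phi^\perp=\Ec\phi-\Pi\phi$ is annihilated by $\Pi_*$. Hence
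\[\Pi_*\phi=a,\qquad\Pi_*f=\Pi f-\sigma\beta\,a\cdot\mu(\phi^\perp f).\]
The first identity gives $(\Pi\otimes\Pi_*)\Theta=0$. Together they give
\[(\Pi_*\otimes\Pi_*)\Theta=-\beta\sum_{l,j}c_{lj}\,a_l\otimes a_j,\]
which is antisymmetric. Finally $\la\Pi X\phi_j,a_j\ra_*=\la\Pi X\phi_j,\phi_j\ra_*$ and $M\phi_j=(1+\sigma\beta\lambda_j)\phi_j$, so that
\[\E\,\Theta(\xi,\xi)=\sigma\sum_j\la X\phi_j^\perp,\phi_j\ra_*=\sigma\sum_j\frac{c_{jj}}{1+\sigma\beta\lambda_j}=0.\qedhere\]
\end{proof}

\subsection{Cancellation of the resonances}

We complexify the spaces, the scalar products being antilinear in the first variable.

\begin{lem}\label{reson}
Let $\omega\in\R\setminus\{0\}$ and $Ge=i\omega e$.

\textbf{(a)} If $Ae'=i\omega e'$, then $\Theta$ is orthogonal to $e'\otimes\bar e$ in $L^2_0\otimes L^2_*$.

\textbf{(b)} If $Ge'=i\omega e'$, then $\Theta^s$ is orthogonal to $e'\otimes\bar e$ in $L^2_*\otimes L^2_*$.
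\end{lem}

\begin{proof}
The terms $\Pi X\phi_j\otimes a_j$ of~\eqref{Theta} belong to $\Nc\otimes\Nc$. They do not contribute, since $\bar e$ is orthogonal to $\Nc$ in $L^2_*$. Let $f=M^{-1}e$ and $R=A/(i\omega)$. The operator $R$ is self-adjoint on $L^2_0$ and commutes with $e^{sX}$. We have
\[f=Re,\qquad\sigma\beta\Kc f=e-f=(1-R)e.\]

(a) Up to the factor $\sigma$, the scalar product is
\[\sum_j\la e',X\phi_j\ra\,\mu(f\phi_j)=\la e',X\Kc f\ra.\]
Since $Re'=e'$, we have $\la e',e^{sX}(1-R)e\ra=0$ for all $s$. Thus $\la e',e^{sX}\Kc f\ra=0$. The function $\Kc f$ is smooth and bounded with bounded gradient, so we may differentiate at $s=0$.

(b) Let $f'=M^{-1}e'=Re'$. Up to the factor $\sigma/2$, the scalar product is $\la f',X\Kc f\ra+\la X\Kc f',f\ra$. This is the derivative at $0$ of
\[\chi(s)=\la f',e^{sX}\Kc f\ra-\la e^{-sX}\Kc f',f\ra.\]
For any $s$, we have
\begin{align*}
\sigma\beta\,\chi(s)&=\la f',e^{sX}(e-f)\ra-\la e'-f',e^{sX}f\ra\\
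&=\la Re',e^{sX}e\ra-\la e',e^{sX}Re\ra=0.\qedhere
\end{align*}
\end{proof}

\subsection{Construction of the correctors}

\begin{prop}\label{corr}
Let $z$ have law $\mu$ and be independent of $\xi$. For any $\eta>0$, there exist $F_1$ and $F_2$ in the algebraic tensor product $\Cc\otimes\Cc$ such that
\[\E\big[(\Theta-G_1F_1)(z,\xi)^2\big]\leq\eta^2,\qquad\E\big[(\Theta-G_2F_2)(\xi,\xi)^2\big]\leq\eta^2.\]
\end{prop}

\begin{proof}
The tensor sum of two skew-adjoint operators is essentially skew-adjoint on the algebraic tensor product of two cores (theorem~VIII.33 of~\cite{RS}). Hence the closure of $G_i(\Cc\otimes\Cc)$ is the orthogonal complement of the space of the tensors which are invariant under $e^{tG_i}$.

An invariant tensor is a Hilbert--Schmidt operator $S$ satisfying $Se^{tG}=e^{tA}S$ if $i=1$, and $Se^{tG}=e^{tG}S$ if $i=2$. The compact operator $S^*S$ commutes with $e^{tG}$. Its eigenspaces for nonzero eigenvalues have finite dimension, so they are spanned by eigenvectors of $G$, and $S$ maps these to eigenvectors with the same eigenvalue. The invariant tensors are therefore generated by $\Nc\otimes\Nc$ and by the tensors $e'\otimes\bar e$ of lemma~\ref{reson}.

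By lemmas~\ref{zero} and~\ref{reson}, we can make $\|\Theta-G_1F_1\|_{L^2_0\otimes L^2_*}$ and $\|\Theta^s-G_2F_2\|_{L^2_*\otimes L^2_*}$ arbitrarily small, with real $F_1$ and $F_2$. The first expectation is the square of the first norm. Next, $(\Theta-G_2F_2)(\xi,\xi)$ is centred, by lemma~\ref{zero} and because $\la Gf,f'\ra_*+\la f,Gf'\ra_*=0$. By Wick's formula, its variance is $2\|(\Theta-G_2F_2)^s\|^2\leq2\|\Theta^s-G_2F_2\|^2$.
\end{proof}

\subsection{Perturbation}

We fix $\eta>0$ and the tensors $F_1,F_2$ of proposition~\ref{corr}. We denote by $\E_N$ the expectation under $\P_N$. Let $\mathsf F_\tau=F_2(\xi^N_\tau,\xi^N_\tau)$. By proposition~\ref{gen},
\[\frac{d\mathsf F_\tau}{d\tau}=\sqrt N\,(G_2F_2)(\xi^N_\tau,\xi^N_\tau)+\mathsf R_\tau,\]
where $\mathsf R$ is a finite sum of terms $\sigma\,\xi^N(f')\,\xi^N(\phi)\cdot\xi^N(\{f,\phi\})$ with $f,f'\in\Cc$. Differentiating the perturbed observable $\xi^N_\tau(g)-N^{-1/2}\mathsf F_\tau$, we obtain
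\begin{multline*}
\int_0^\tau\Theta(\xi^N_s,\xi^N_s)\,ds=\int_0^\tau(\Theta-G_2F_2)(\xi^N_s,\xi^N_s)\,ds\\
+\frac{\mathsf F_\tau-\mathsf F_0}{\sqrt N}-\frac1{\sqrt N}\int_0^\tau\mathsf R_s\,ds.
\end{multline*}
By stationarity and proposition~\ref{static}(a), the moments of $\mathsf F_\tau$, $\mathsf R_\tau$ and $(G_2F_2)(\xi^N_\tau,\xi^N_\tau)$ are bounded uniformly in $N$ and $\tau$. In particular
\[\E_N\sup_{\tau\leq T}\mathsf F_\tau^2\leq\E_N\mathsf F_0^2+2\int_0^T\E_N\Big|\mathsf F_s\frac{d\mathsf F_s}{ds}\Big|\,ds\leq C\sqrt N.\]
The supremum of the last two terms is thus $O(N^{-1/4})$ in $L^1(\P_N)$. By stationarity, the expected supremum of the first one is at most
\[T\,\E_N\big|(\Theta-G_2F_2)(\xi^N,\xi^N)\big|.\]
This variable is a continuous quadratic function of $\xi^N(f)$ for a single bounded Hilbert-valued function $f$. By propositions~\ref{static} and~\ref{corr}, the bound converges to a number which is at most $T\eta$. Since $\eta$ is arbitrary, the first assertion of theorem~\ref{main} holds.

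For the second one, we take $\mathsf F_\tau=F_1(z^N_1(\tau),\xi^N_\tau)$. Its derivative is $\sqrt N(G_1F_1)(z_1^N,\xi^N)+\mathsf R$, where $\mathsf R$ is now a finite sum of terms
\[\sigma\,\xi^N(\phi)\cdot\Big(\{f,\phi\}(z_1^N)\,\xi^N(f')+f(z_1^N)\,\xi^N(\{f',\phi\})\Big).\]
These have bounded moments, and the three estimates above apply without change. The statement for $\mu^{\otimes N}$ follows from proposition~\ref{static}(c).\qed

\section{Proof of theorem~\ref{plasma}}\label{proof2}

\subsection{Computation of the averages}

Along the one-particle motion, $q$ is fixed, $\rho$ rotates with frequency $|b|$ and, if $d=3$, $x_3$ moves with constant speed $v_3$. The ratio $v_3/b$ is almost surely irrational. Thus $\Pi$ is the average over the angle of $\rho$ and over $x_3$. It maps $e^{ik\cdot x}$ to $j_k$ if $k\in\Z^2$, and to $0$ otherwise. By~\eqref{dress}, the Fourier coefficients of $\psi^N$ vanish outside $\Z^2$, and on $\Z^2$ they satisfy
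\[\psi_k=w_k\big(\zeta^N(j_{-k})-\beta(1-\Gamma_k)\psi_k\big),\qquad\text{i.e.,}\qquad\psi_k=\frac{w_k}{\varepsilon_k}\zeta^N(j_{-k}).\]
Let $g\in V\cap C^\infty_c$. As a function of $(x,v)$, it satisfies the hypotheses of theorem~\ref{main}, and
\[\{g,\psi^N\}=b^{-1}\,\nabla^\perp\psi^N(q+\rho)\cdot(\nabla_qg-\nabla_\rho g).\]
The vector $\nabla_\rho g$ is $\rho$ times a radial function, and $\rho\cdot\nabla^\perp\psi^N(q+\rho)$ is a derivative in the angle of $\rho$. This term has average zero, whence
\begin{equation}
\Pi\{g,\psi^N\}=u[\zeta^N]\cdot\nabla_qg.\label{drift}
\end{equation}
We denote by $\|\cdot\|_{n}$ the norm of $C^n_b(\T^2\times\R^2)$. We have $\|g\|_V\leq C\|g\|_4$, and $\|j_k\|_n\leq C_n(1+|k|)^n$ because $j_k$ is an average of plane waves. Since $(w_k)$ decays faster than any power, $\zeta\mapsto u[\zeta]$ is a bounded linear map from $V'$ to $C_b^n$ for every $n$.

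\subsection{Tightness}

Let $(g_n)$ be an orthonormal basis of $V$ made of functions in $C_c^\infty$. In dimension four, $H^4$ embeds into $C_b^1$. Parseval's identity, applied to the evaluations of $g$ and $\nabla g$ at a point, gives
\[\sum_n\big(g_n^2+|\nabla g_n|^2\big)(q,\rho)\leq C(1+|\rho|^2)^2.\]
Hence the numbers $s_n=\mu(g_n^2+|\nabla g_n|^2)$ are summable. Since $\sigma=1$, the function $D_N(1+|\xi^N(\phi)|^2)$ is bounded uniformly in $N$. Proposition~\ref{gen} and stationarity then give
\[\E_N\|\zeta^N_\cdot(g_n)\|^2_{H^1(0,T)}\leq C_T\,s_n.\]
We choose positive numbers $\ell_n\to\infty$ with $\sum\ell_ns_n<\infty$. By Ascoli's theorem, the sublevel sets of $\sum_n\ell_n\|\zeta_\cdot(g_n)\|^2_{H^1(0,T)}$ are relatively compact in $C([0,T],V')$. So $(\zeta^N)$ is tight under $\P_N$. The derivatives of $q_i^N$ and $|\rho_i^N|$ are bounded by $C|\xi^N(\phi)|$, hence in $L^2([0,T]\times\P_N)$, and these processes are tight as well. Proposition~\ref{static}(c) gives tightness under $\mu^{\otimes N}$.

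\subsection{Uniqueness for equation~\eqref{G}}

Let $\zeta,\zeta'\in C([0,T],V')$ be two solutions with $\zeta_0=\zeta'_0$, and let $u,u'$ be their velocity fields. A cutoff in $|\rho|$ commutes with $u\cdot\nabla_q$, so the weak formulation extends to all $g\in C_b^\infty$ which are radial in $\rho$. We fix such a function $g$ and $\tau\leq T$. Let $g_s$ be the composition of $g$ with the flow of $u$ from time $s$ to time $\tau$, where $\rho$ is a parameter. The map $s\mapsto g_s$ is $C^1$ with values in every $C_b^n$, the function $g_s$ is radial in $\rho$, and
\[\partial_sg_s+u_s\cdot\nabla_qg_s=0,\qquad g_\tau=g,\qquad\|g_s\|_5\leq C\|g\|_5.\]
Here and below, $C$ depends on the two solutions but not on $g$ or $\tau$. Differentiating $\zeta_s(g_s)$ and $\zeta'_s(g_s)$, we find
\[|(\zeta_\tau-\zeta'_\tau)(g)|=\Big|\int_0^\tau\zeta'_s\big((u_s-u'_s)\cdot\nabla_qg_s\big)ds\Big|\leq C\|g\|_5\int_0^\tau\|u_s-u'_s\|_4\,ds.\]
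We apply this to $g=j_{-k}$ and we sum over $k$:
\[\|u_\tau-u'_\tau\|_4\leq C\sum_kw_k(1+|k|)^{10}\int_0^\tau\|u_s-u'_s\|_4\,ds.\]
Gronwall's lemma gives $u=u'$, and the previous inequality gives $\zeta=\zeta'$.

\subsection{Identification of the limit}

For $g\in V\cap C_c^\infty$, the maps $\zeta\mapsto\zeta(u[\zeta]\cdot\nabla_qg)$ and $(\zeta,q,r)\mapsto(u[\zeta]\cdot\nabla_qg)(q,r)$ are continuous. By theorem~\ref{main}, formula~\eqref{drift} and exchangeability, any limit point solves~\eqref{G} and satisfies
\[\frac d{d\tau}g(q_i,r_i)=(u[\zeta]\cdot\nabla_qg)(q_i,r_i).\]
This holds almost surely for a countable dense family of functions $g$, and then for all of them. It follows that $\dot r_i=0$ and $\dot q_i=u[\zeta](q_i,r_i)$.

The solutions of this system form a closed subset of a Polish space of paths. On this subset, evaluation at time $0$ is continuous and injective, so its inverse is Borel by the Lusin--Souslin theorem. The law of a limit point is thus determined by its initial law. The latter is given by the central limit theorem under $\mu^{\otimes N}$, and by proposition~\ref{static}(b) under $\P_N$. The stated variance follows because $\Kc$ has the eigenfunctions $e^{ik\cdot x}$, $k\neq0$, with eigenvalues $w_k$, and vanishes on their orthogonal complement. Hence the whole sequence converges. Under $\P_N$, stationarity passes to the limit.\qed

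\section{Proof of theorem~\ref{stars}}\label{proof3}

\subsection{The averaged torque}

The formula
\[(\delta^2+|x|^2)^{-1/2}=\frac2{\sqrt\pi}\int_0^\infty e^{-s^2\delta^2}e^{-s^2|x|^2}ds\]
shows that $W$ fits our model with $\sigma=-1$, and that $\kappa$ has a positive density and an exponential moment. Thus $\Phi$ is real-analytic. It is radial because $\mu$ is the unique minimizer of $\Fc$, and $\Delta\Phi>0$ because $\Delta W=3\delta^2(\delta^2+|x|^2)^{-5/2}$. Proposition~\ref{central} in the appendix gives $\Pi f=m_I(f)$ for continuous $f\in L^2(\mu)$. By density, every invariant function is a function of $I$.

The measures $m_I$ are equivariant under rotations. Differentiating this property, we get $\Pi(x\times\nabla\psi)=L\times\nabla_L(\Pi\psi)$, where only derivatives tangent to the spheres $|L|=\text{const}$ occur. In particular $L\cdot\Tc[\psi]=0$. We set
\[\mathsf t(I)=-m_I(x\times\nabla\phi)\in\Hc^3.\]
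This function belongs to $L^2(\mu)$, and $\Tc[\psi]=\sigma\,\xi(a)\cdot\mathsf t$ for the dressed potential of $\xi$. Since $\{h,\psi\}=-A\psi$ and $\{L,\psi\}=-x\times\nabla\psi$, we have
\begin{equation}
\Pi\{\gamma_n,\psi\}=\Tc[\psi]\cdot\nabla_L\gamma_n.\label{torque}
\end{equation}

\subsection{Tightness and identification of the limit points}

The functions $\gamma_n\circ I$ are smooth first integrals with compact support. By propositions~\ref{static}(a) and~\ref{gen}, the derivative of $\xi^N(\gamma_n)$ is bounded in $L^2(\P_N)$. The same is true of the derivative of $I(z_1^N)$, which is at most $C(|x_1|+|v_1|)|\xi^N(\phi)|$. Tightness follows.

A limit point is stationary. At each time, its two components have the laws of $\xi$ and of $I$ under $\mu$, and they are independent. The field $\xi_\tau$ therefore extends, by continuity in $L^2$, to all the square integrable functions of $I$ with values in $\R$ or $\Hc$. This gives a meaning to~\eqref{bilin}.

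The functions $a$ and $\Pi\{\gamma_n,\phi\}$ are bounded functions of $I$. We approximate them in $L^{2r}(\mu)$ by finite sums $\sum_l\gamma_l(I)y_l$ with $y_l\in\Hc$. After this replacement, the time integrals of the expressions~\eqref{bilin} are continuous functions of the path. By proposition~\ref{static}(a), stationarity and the Cauchy--Schwarz inequality, the error is arbitrarily small in $L^1$, uniformly in $N$ and for the limit process. We can thus pass to the limit in theorem~\ref{main}. With~\eqref{torque}, we get the equation for $\xi_\tau(\gamma_n)$, and
\[\gamma_n(I(\tau))-\gamma_n(I(0))=\int_0^\tau\big(\Tc[\psi_s]\cdot\nabla_L\gamma_n\big)(I(s))\,ds.\]
Almost surely, the torque is integrable in time, so this identity extends to $C_0^1(\R^4)$. Taking functions which coincide with the coordinates on large balls, we obtain the equations for $E$ and $L$. The modulus of $L$ is constant since $L\cdot\Tc=0$.

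\subsection{The orbital planes move}

The torque $\Tc[\psi_s](I(s))$ is a fixed square integrable function of a stationary process with continuous paths. Approximating this function by bounded continuous ones, we see that the torque is continuous in $s$ with values in $L^2$. Hence $(L(\tau)-L(0))/\tau$ converges in $L^2$ to $\sigma\,\xi_0(a)\cdot\mathsf t(I(0))$. Given $I(0)$, the three components of this vector are the centred Gaussian variables
\[\sigma\,\xi_0\big(\Ec^{-1}\mathsf t_c(I(0))\cdot\Pi\phi\big),\qquad c\in\{1,2,3\}.\]
Let $\Hc_1=\{y\in\Hc:y\cdot\Pi\phi=0\ \ \mu\text{-a.e.}\}$. If $y\in\Hc_1$, then $y\cdot\mathsf t=-L\times\nabla_L(y\cdot\Pi\phi)$ vanishes almost everywhere. By separability, $\mathsf t_c(I)$ is orthogonal to $\Hc_1$ for almost every $I$. If the variance of the $c$-th component is zero, then $\Ec^{-1}\mathsf t_c\in\Hc_1$. This forces $\mathsf t_c\cdot\Ec^{-1}\mathsf t_c=0$, and so $\mathsf t_c=0$.

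It remains to check that $\mathsf t(I)\neq0$. As a function of $k$,
\[\mathsf t(I)(k)=k\times\nabla_k\int\big(\cos(k\cdot x)+\sin(k\cdot x)\big)\,dm_I.\]
Suppose that it vanishes $\kappa$-almost everywhere. Then the integral is a radial function of $k$, so the law of $x$ under $m_I$ is invariant under rotations. This is impossible, because this law is carried by a plane with the origin removed.\qed

\section*{Appendix: a proposition on central forces}

\begin{prop}\label{central}
Let $\Phi$ be a radial real-analytic function on $\R^3$ which tends to $+\infty$ at infinity, satisfies $\Delta\Phi>0$ and is not of the form $c_0+c_1|x|^2$. Outside a negligible set which is defined by a condition on $(E,|L|)$, we have $L\neq0$, and the orbit of $z$ is equidistributed with respect to a probability measure $m_{I(z)}$ on the level set of $I$. A rotation $O$ maps $m_{(E,L)}$ to $m_{(E,OL)}$.
\end{prop}

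\begin{proof}
We have $(r^2\Phi')'>0$, so $r^3\Phi'$ increases from $0$ to $+\infty$ with a positive derivative. For $\ell>0$, the effective potential $\Phi(r)+\ell^2/(2r^2)$ tends to $+\infty$ at both ends of $(0,\infty)$ and has a single critical point, which is a non-degenerate minimum. Let $E_0(\ell)$ be its minimal value. If $\ell=|L|>0$ and $E>E_0(\ell)$, the level set of $I$ is a two-dimensional torus. The flow returns to the circle of the pericentres after a constant time, rotated by an angle $\vartheta(E,\ell)$. By the implicit function theorem, $\vartheta$ is real-analytic on the connected set $\{\ell>0,\ E>E_0(\ell)\}$.

As in the proof of Bertrand's theorem, we consider nearly circular orbits. When the orbit tends to the circle of radius $r$, $\vartheta$ tends to $2\pi(3+r\Phi''/\Phi')^{-1/2}$. This quantity tends to $\pi$ when $r\to0$, since $\Phi''(0)>0$. If $\vartheta$ were constant, we would have $r\Phi''=\Phi'$ for all $r$, which is excluded. Hence $\vartheta/2\pi$ is irrational for almost every $(E,\ell)$. It is also irrational for almost every $z$, because $z\mapsto(E,|L|)$ is a submersion almost everywhere. On the corresponding tori, the flow has a unique invariant probability measure. Equidistribution and equivariance follow from this uniqueness.
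\end{proof}

\end{document}
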